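\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\Qb}{\overline{Q}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Breakdown in the fast rotation limit]
{Finite time breakdown in the fast rotation limit of the three-dimensional Euler and Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
As the Rossby number tends to zero, the rotating Euler equations in a periodic box reduce to an averaged system of resonant interactions. Babin, Mahalov and Nicolaenko proved that this system is globally regular in almost every box, and in every box if viscosity is present. We prove that without viscosity it can break down. For every $r>0$ and a dense set of aspect ratios, there are $C^\infty$ data for which the $H^r$ norm of the limiting solution becomes infinite in finite time. Consequently, the Euler solutions with these fixed data obey no $H^r$ bound uniform in the rotation rate. The same holds for stratified fluids, for every ratio of buoyancy to Coriolis frequency which allows three waves to resonate. The proof rests on the fact that all pressureless rotating flows have the same period. This lets one pair of waves resonate with two such flows of different scales, and embeds an infinite Toda-type lattice in the limit system. A $\delta$-perturbation of a pressureless flow then breaks down at a time of order $\ln(\delta^{-1})$.
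\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

Our subject is an ideal incompressible fluid in a periodic box which rotates rapidly about the vertical axis. Fast rotation is known to regularize such flows. For almost every shape of the box, a given smooth datum generates solutions which stay uniformly smooth on any prescribed time interval, once the rotation is fast enough \cite{BMN96,BMN97}. With viscosity, no box needs to be excluded \cite{BMN99}. This leaves the question of whether the exceptional boxes can be removed from the inviscid theory as well. We prove that they cannot.

The equations, posed on a torus with periods $L_1,L_2,L_3$, are
\begin{equation}\label{euler}
\pa_t u+u\cdot\nabla u+\nabla P=\frac1\ep Ju,\qquad \nabla\cdot u=0,\qquad Ju:=(u_2,-u_1,0),
\end{equation}
where $\ep$ is the Rossby number. Eliminating the pressure gives a system of the form
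\begin{equation}\label{abs}
\pa_tU+\frac1\ep LU+Q(U,U)=0,
\end{equation}
in which $L$ is a skew-adjoint Fourier multiplier and $Q$ is the projected advection term. As $\ep\to0$ with the datum fixed, $e^{tL/\ep}U$ converges to the solution of the \emph{limit system}
\begin{equation}\label{limit}
\pa_tW+\Qb(W,W)=0,\qquad
\Qb(W,W'):=\lim_{S\to\infty}\frac1S\int_0^Se^{sL}Q(e^{-sL}W,e^{-sL}W')\,ds,
\end{equation}
for as long as that solution is smooth; see \cite{Sc94,BMN97,CDGG06}. The problem is therefore to decide whether smooth solutions of \eqref{limit} are global in every box.

We start from an idea of Cheng and Tadmor \cite{CT08}. Building on \cite{LT04}, they take the \emph{pressureless} equations $\pa_tu+u\cdot\nabla u=\ep^{-1}Ju$ as the first approximation to a rapidly rotating compressible flow. The global smooth solutions of these equations all have the period $2\pi\ep$, whatever their profile. A second approximation accounts for the pressure, and an energy estimate keeps the exact flow nearby for a logarithmically long time. We follow the same three steps, but we use the common period to produce a cascade.

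The pressureless flows which we need are the \emph{inertial oscillations}, in which each horizontal layer moves rigidly on a circle. They are discussed in Section \ref{sec:2}. Suppose that two waves, with vertical wave numbers $n+1$ and $n$, have frequencies which add up to the inertial frequency. Since that frequency does not depend on the scale, the pair resonates with two inertial oscillations at once, those of wave numbers $1$ and $R:=2n+1$. The same pair dilated by $R$ connects the wave numbers $R$ and $R^2$, and so on. A single condition on the box thus creates an infinite chain of resonances. In Section \ref{sec:3} we show that the chain carries exact solutions of \eqref{limit}, governed by
\begin{equation}\label{toda}
\dot a_j=\gamma\big(\theta R^{j-1}y_{j-1}^2-R^jy_j^2\big),\qquad
\dot y_j=\gamma R^j(a_j-\theta a_{j+1})\,y_j,\qquad j\ge0 .
\end{equation}
Here $a_j$ is the amplitude of the $j$-th inertial oscillation, $y_j$ is that of the $j$-th pair of waves, $y_{-1}=0$, and $\gamma>0$, $\theta\in(\frac13,1)$ are constants.

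In Section \ref{sec:4} we prove that this lattice breaks down, and deduce our main result, Theorem \ref{thm:euler}. Given $r>0$, it provides a dense set of ratios $L_1/L_3$, an inertial oscillation with datum $U^\flat$, and a $C^\infty$ field $V$ with the following property. For small $\delta>0$, the solution of \eqref{limit} issued from $U^\flat+\delta V$ satisfies
\[
\lim_{t\uparrow T_*}\|W(t)\|_{H^r}=\infty,\qquad C^{-1}\ln(\delta^{-1})\le T_*\le C\ln(\delta^{-1}).
\]
The solution of \eqref{euler} with the same datum reaches, at a time $t_\ep<T_*$, the size
\[
\|u(t_\ep)\|_{H^r}\ge c\,|\ln\ep|^{\beta},\qquad \beta>0.
\]
Neither the datum nor $T_*$ depends on $\ep$. In particular, the enstrophy on $[0,T_*]$ is unbounded as the rotation rate increases. We stress that the singularity belongs to the limit system. We do not prove that \eqref{euler} becomes singular for a fixed $\ep>0$, and we make no claim about \eqref{euler} in the cubic box.

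In Section \ref{sec:strat} we extend the result to the rotating Boussinesq equations,
\begin{equation}\label{bouss}
\pa_tu+u\cdot\nabla u+\nabla P=\frac1\ep\big(fJu+Nb\,e_3\big),\quad
\pa_tb+u\cdot\nabla b=-\frac N\ep u_3,\quad\nabla\cdot u=0,
\end{equation}
where $b$ is the buoyancy and $f,N\ge0$ are the scaled Coriolis and buoyancy frequencies. All wave frequencies lie between $f$ and $N$. If $\frac12\le N/f\le2$, then no three waves resonate, and the limit system consists of the quasi-geostrophic equation and a linear equation for the waves \cite{BMNZ97,EM98}. Theorem \ref{thm:bouss} gives breakdown, in a dense set of boxes, for \emph{every} other ratio $N/f$. It also gives breakdown in \emph{every} box, for a dense set of such ratios.

We turn to earlier work, referring to \cite{CDGG06} for a general account. The global regularity of the viscous limit systems in all boxes was proved in \cite{BMN99,BMN00}. It relies on the sparseness of resonances, which weakens the nonlinearity enough for the Laplacian to control it. In the cubic box, Kishimoto and Yoneda \cite{KY18} reduced the required dissipation to $(-\Delta)^\alpha$, $\alpha>\frac34$. Without viscosity, a class of resonant boxes was handled in \cite{BMN01} by splitting the resonant system into finite-dimensional blocks. The closest result in the opposite direction is due to Golse, Mahalov and Nicolaenko \cite{GMN08}, who used finitely many resonant triads in a cylinder to obtain large but finite bursts of enstrophy. To our knowledge, no singular solution of \eqref{limit} was known. A singularity for the Euler equations themselves was recently reported in \cite{Zh26}. We do not use that result, and it concerns a different regime from the limit $\ep\to0$ with a fixed datum.

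Several ingredients have precedents. The decay of a wave into two waves of lower frequency is the classical parametric instability \cite{Ha67,MB77}. Sets of modes closed under resonances were used in \cite{CKSTT10} to obtain finite growth of Sobolev norms; see \cite{CGIS26,LMMT26} for recent results on resonant growth in quasilinear equations. Blow-up is well known for dyadic models of fluids \cite{KP05,KZ05}, and small seeds which separate the stages of a cascade appear in Tao's averaged Navier--Stokes equation \cite{Ta16}. Those models are obtained by modifying the nonlinearity. The new point here is that the common period of the pressureless flows places a singular shell model inside the true limit of the Euler equations, with no truncation.

\section{First approximation -- the pressureless flows}\label{sec:2}

Until Section \ref{sec:strat} we consider \eqref{bouss} with
\[
f=1,\qquad N=\kappa\in[0,\tfrac12).
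\]
The Euler equations \eqref{euler} are the case $\kappa=0$, $b\equiv0$. With $U=(u,b)$, the system has the form \eqref{abs}, where
\[
LU=-\mathbb P(u_2,-u_1,\kappa b,-\kappa u_3),\qquad Q(U,U')=\mathbb P(u\cdot\nabla U'),
\]
and $\mathbb P$ is the Leray projection acting on the first three components.

\medskip\noindent
\emph{Notations}. We write $\|\cdot\|_m$ for the $H^m$ norm and $s=t/\ep$ for the fast time. The group $e^{sL}$ is unitary on every $H^m$. For wave vectors $p=(p_1,p_3)$ and $q=(q_1,q_3)$ we put
\[
p\times q:=p_1q_3-p_3q_1,\qquad [p,q]:=p_3q_3+\kappa^2p_1q_1 .
\]

For any horizontal vector field $u_0(x_3)$, the inertial oscillation
\[
u=e^{tJ/\ep}u_0(x_3),\qquad b=0,\qquad P=0
\]
solves \eqref{bouss}, because its advection term vanishes. On every horizontal plane it is a solution of the pressureless system of \cite{LT04,CT08}, and its period $2\pi\ep$ is independent of $u_0$.

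We shall perturb these flows within the class of mean-zero fields independent of $x_2$. Such a field is described by three scalars $(\psi,v,b)$, with $u=(\pa_3\psi,v,-\pa_1\psi)$. The linear equation $\pa_sU+LU=0$ becomes
\[
\pa_s\Delta\psi=\pa_3v-\kappa\pa_1b,\qquad \pa_sv=-\pa_3\psi,\qquad \pa_sb=\kappa\pa_1\psi .
\]
On fields proportional to $e^{ik\cdot x}$, $k=(k_1,k_3)\ne0$, the eigenvalues of $L$ are $0$ and $\pm i\omega(k)$, where
\[
\omega(k)=\frac{[k,k]^{1/2}}{|k|}=\varphi\Big(\Big|\frac{k_3}{k_1}\Big|\Big),\qquad
\varphi(\xi):=\sqrt{\frac{\xi^2+\kappa^2}{\xi^2+1}} .
\]
The function $\varphi$ increases strictly from $\varphi(0)=\kappa$ to $\varphi(\infty)=1$. If $\omega(k)\neq0$, the kernel is spanned by
\begin{equation}\label{kernel}
(\psi,v,b)=(0,\kappa k_1,k_3)\,e^{ik\cdot x}.
\end{equation}

A \emph{mode} is a wave vector $k$ together with a frequency $\sigma_k=\pm\omega(k)\ne0$. We denote it by $k$, and write $-k$ for the mode $(-k,-\sigma_k)$. The corresponding solution of the linear equation is
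\begin{equation}\label{mode}
U_k:\qquad(\psi,v,b)=(-i\sigma_k,-ik_3,i\kappa k_1)\,e_k,\qquad e_k:=e^{i(k\cdot x-\sigma_ks)} .
\end{equation}
Note that $U_{-k}=\overline{U_k}$ and $|U_k|^2=2\sigma_k^2|k|^2$. The inertial oscillations are made of the modes with $k_1=0$, all of which have frequency $\pm1$. A \emph{triad} is a set of three modes whose wave vectors and frequencies both sum to zero.

The next lemma selects the horizontal wave number of the waves.

\begin{lemma}\label{lem:h}
Let $n\ge1$ be an integer and $R=2n+1$. There is a unique $h>0$ such that
\[
\omega_+:=\varphi\Big(\frac{n+1}h\Big)\quad\text{and}\quad\omega_-:=\varphi\Big(\frac nh\Big)\quad\text{satisfy}\quad\omega_++\omega_-=1 .
\]
It is a continuous, strictly increasing function of $\kappa$. Write $\omega_\pm=\frac12\pm\eta$, and define $\xi_0$ by $\varphi(\xi_0)=\frac12$. Then $\eta>0$, and as $n\to\infty$, locally uniformly in $\kappa$,
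\begin{equation}\label{asym}
\frac nh\to\xi_0,\qquad 2\eta h\to\varphi'(\xi_0),\qquad \eta R\to\frac38\cdot\frac{1-4\kappa^2}{1-\kappa^2}.
\end{equation}
\end{lemma}

\begin{proof}
The sum $\omega_++\omega_-$ decreases strictly from $2$ to $2\kappa<1$ as $h$ goes from $0$ to $\infty$, and it increases strictly with $\kappa$. This proves the assertions on $h$. The first limit follows from $n/h<\xi_0<(n+1)/h$, and the second from the mean value theorem. Hence $\eta R\to\xi_0\varphi'(\xi_0)$. This number is computed from the identity
$(1-\kappa^2)\,\xi\varphi\varphi'=(\varphi^2-\kappa^2)(1-\varphi^2)$.
\end{proof}

\section{Second approximation -- the resonant chain}\label{sec:3}

In this section $L_1=2\pi/h$ and $L_3=2\pi$. Let $\M$ consist of the following modes, for all \emph{levels} $j\ge0$ and all choices of signs:
\[
\begin{array}{ll}
\text{inertial modes:}&\pm\big(R^j(0,\pm1),\,1\big),\\[2pt]
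\text{upper waves:}&\pm\big(R^j(h,\pm(n+1)),\,\omega_+\big),\\[2pt]
\text{lower waves:}&\pm\big(R^j(-h,\pm n),\,\omega_-\big).
\end{array}
\]
The set $\M$ contains the two triads
\begin{equation}\label{basic}
p=\big((h,n+1),\omega_+\big),\qquad q=\big((-h,\mp n),\omega_-\big),\qquad k=\big((0,-l),-1\big),
\end{equation}
where $l=1$ for the upper sign and $l=R$ for the lower sign. The \emph{chain triads} are those obtained from \eqref{basic} by dilating the wave vectors by $R^j$, by replacing each mode by its negative, and by reflecting the wave vectors in the $x_3$ direction.

Every wave of level $j$ lies in exactly two chain triads, whose inertial modes have levels $j$ and $j+1$. Every inertial mode of level $j$ lies in one chain triad with waves of level $j$ and, if $j\ge1$, in one with waves of level $j-1$. The following lemma, proved in the appendix, excludes all other wave resonances.

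\begin{lemma}\label{lem:gap}
For all sufficiently large $n$ there is $g>0$ with the following property. If $p,q\in\M$ and $p\times q\ne0$, then either $p$ and $q$ belong to a common chain triad, or
\begin{equation}\label{gap}
\big|\,|\sigma_p+\sigma_q|-\omega(p+q)\big|\ge g .
\end{equation}
The threshold for $n$ is uniform for $\kappa$ in compact subsets of $(0,\frac12)$.
\end{lemma}

Next we compute the interaction of two modes. The structure described below is classical, but we need the exact coefficients.

\begin{lemma}\label{lem:coef}
Let $p,q$ be modes with $p\times q\neq0$, and let $F_{pq}=Q(U_p,U_q)+Q(U_q,U_p)$.

{\rm(a)} If $\sigma_p+\sigma_q=0$ and $\omega(p+q)\ne0$, then $F_{pq}$ is orthogonal to $\ker L$.

{\rm(b)} If $k,p,q$ form a triad, then the component of $F_{pq}$ along $U_{-k}$ is
$\dfrac{iS}{2\sigma_k|k|^2}\,U_{-k}$, where
\begin{equation}\label{S}
\sigma_kS=(p\times q)\Big(\sigma_k\sigma_p\sigma_q\big(|q|^2-|p|^2\big)+\sigma_p[k,q]-\sigma_q[k,p]\Big).
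\end{equation}
The number $S$ is unchanged when the three modes are permuted or replaced by their negatives. It changes sign under reflection.
\end{lemma}

\begin{proof}
The velocity $u_p$ of $U_p$ satisfies $u_p\cdot\nabla e_q=-i\sigma_p(p\times q)e_pe_q$. For fields independent of $x_2$, the nonlinearity acts on each of $\Delta\psi$, $v$ and $b$ by advection. The components of $F_{pq}$ are therefore
\[
\begin{pmatrix}\Delta\psi\\ v\\ b\end{pmatrix}
=(p\times q)
\begin{pmatrix}\sigma_p\sigma_q(|q|^2-|p|^2)\\ \sigma_qp_3-\sigma_pq_3\\ \kappa(\sigma_pq_1-\sigma_qp_1)\end{pmatrix}e_pe_q .
\]
If $\sigma_q=-\sigma_p$, then $(v,b)$ is a multiple of $\big(-(p+q)_3,\kappa(p+q)_1\big)$. Comparison with \eqref{kernel} proves (a).

For (b), take the mean of $F_{pq}\cdot U_k$, using $\int\nabla\psi\cdot\nabla\psi'=-\int\psi'\Delta\psi$. By \eqref{mode}, the result is $i$ times the right side of \eqref{S}. Division by $|U_k|^2=2\sigma_k^2|k|^2$ gives the stated component.

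Since $k+p+q=0$, we have $2[k,q]=\sigma_p^2|p|^2-\sigma_k^2|k|^2-\sigma_q^2|q|^2$, and likewise for $[k,p]$. Substituting these in \eqref{S} and using $\sigma_k+\sigma_p+\sigma_q=0$, we obtain
\[
S=\frac{p\times q}2\Big(\sigma_k|k|^2(\sigma_q-\sigma_p)+\sigma_p|p|^2(\sigma_k-\sigma_q)+\sigma_q|q|^2(\sigma_p-\sigma_k)\Big).
\]
The symmetries follow, because $p\times q=q\times k=k\times p$.
\end{proof}

For the triads \eqref{basic} we have $p\times q=hl$, $|p|^2-|q|^2=l(p_3-q_3)$, $[k,q]=-lq_3$ and $[k,p]=-lp_3$. Thus \eqref{S} gives
\begin{equation}\label{Sbasic}
S=-hl^2G_l,\qquad G_l:=\omega_-(1+\omega_+)p_3-\omega_+(1+\omega_-)q_3 .
\end{equation}
In terms of $\eta$,
\[
G_1=(\tfrac34-\eta^2)R-\eta,\qquad G_R=\tfrac34-\eta^2-\eta R .
\]
With $|p|$ and $|q|$ as in \eqref{basic}, the constants of \eqref{toda} are defined by
\begin{equation}\label{gt}
\gamma:=\frac{hG_1}{8\sqrt{\omega_+\omega_-}\,|p||q|}>0,\qquad \theta:=\frac{RG_R}{G_1}.
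\end{equation}
We have $\theta<1$, since $\eta R^2>\eta$. By \eqref{asym}, $\theta$ tends to $\frac{1+2\kappa^2}{2-2\kappa^2}\ge\frac12$ as $n\to\infty$. From now on $n$ is so large that Lemma \ref{lem:gap} holds and $\theta>\frac13$.

For a real sequence $X=(a_j,y_j)_{j\ge0}$ we put
\[
|X|_m:=\sum_{j\ge0}R^{mj}\big(|a_j|+|y_j|\big).
\]
For $k\in\M$ of level $j$, let $\alpha_k$ be $a_j$, $y_j$ or $-y_j$, according as $k$ is inertial, upper or lower. Our second approximation is
\begin{equation}\label{ansatz}
U^0(t,s):=\sum_{k\in\M}c_k(t)U_k(s),\qquad c_k:=\frac{-i\sgn(k_3)\,\alpha_k}{4|\sigma_k|^{1/2}|k|}.
\end{equation}
This field is real, and $U^0(t,s)=e^{-sL}W(t)$ with $W(t):=U^0(t,0)$. Distinct modes are orthogonal, so
\begin{equation}\label{norms}
\|W\|_m^2\asymp\sum_{j\ge0}R^{2mj}(a_j^2+y_j^2),\qquad m\ge0 .
\end{equation}

\begin{theorem}\label{thm:chain}
Let $X(t)$ solve \eqref{toda} on $[0,T]$, with $|X|_m$ bounded for every $m$. Then $W$ is a smooth solution of \eqref{limit}. Moreover, there is a real divergence-free field $Z(t,s)$ such that
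\begin{equation}\label{Z}
(\pa_s+L)Z=-\pa_tU^0-Q(U^0,U^0),
\end{equation}
and, uniformly in $s$,
\begin{equation}\label{Zbound}
\|Z\|_m\le C_m|X|_{m+1}^2,\qquad\|\pa_tZ\|_m\le C_m|X|_{m+1}^3 .
\end{equation}
\end{theorem}

\begin{proof}
We have $Q(U^0,U^0)=\sum c_pc_qF_{pq}$, summed over unordered pairs in $\M$ with $p\times q\ne0$. Split each $F_{pq}$ into its orthogonal components $F^\mu_{pq}$, where $LF^\mu_{pq}=i\mu F^\mu_{pq}$ and $\mu\in\{0,\pm\omega(p+q)\}$. Call a component resonant if $\mu=\sigma_p+\sigma_q$.

By Lemmas \ref{lem:gap} and \ref{lem:coef}(a), the only nonzero resonant components are those which Lemma \ref{lem:coef}(b) associates with chain triads. The sum $\sigma_p+\sigma_q$ takes finitely many values. Together with \eqref{gap}, this shows that $|\mu-\sigma_p-\sigma_q|$ has a positive lower bound over all nonresonant components.

The resonant components cancel $\pa_tU^0$ if and only if, for every $k\in\M$,
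\[
\dot c_{-k}=-\sum\frac{iS}{2\sigma_k|k|^2}\,c_pc_q,
\]
where the sum runs over the chain triads containing $k$. By \eqref{ansatz}, this reads
\begin{equation}\label{alpha}
\sgn(\sigma_k)\,\dot\alpha_k=\sum\widetilde S\,\alpha_p\alpha_q,\qquad
\widetilde S:=\frac{\sgn(k_3p_3q_3)\,S}{8|\sigma_k\sigma_p\sigma_q|^{1/2}|k||p||q|}.
\end{equation}
The coefficient $\widetilde S$ is invariant under reflection, and it is multiplied by $R^j$ under dilation by $R^j$. When the modes are replaced by their negatives, both $\widetilde S$ and $\sgn(\sigma_k)$ change sign.

By \eqref{Sbasic} and \eqref{gt}, the triads \eqref{basic} have $\widetilde S=-\gamma$ for $l=1$, and $\widetilde S=\gamma\theta$ for $l=R$. Hence \eqref{alpha} is the first equation of \eqref{toda} for every inertial mode, and the second equation of \eqref{toda} for every upper or lower wave. The cancellation therefore holds.

Now set
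\[
Z:=\sum_{\text{nonresonant}}\frac{i\,c_pc_q}{\mu-\sigma_p-\sigma_q}\,F^\mu_{pq}.
\]
Since $(\pa_s+L)F_{pq}^\mu=i(\mu-\sigma_p-\sigma_q)F_{pq}^\mu$, this field satisfies \eqref{Z}. The terms come in conjugate pairs, and each has $H^m$ norm at most $C|\alpha_p||\alpha_q|(|p|+|q|)^{m+1}$. This gives \eqref{Zbound}, because \eqref{toda} implies
\begin{equation}\label{tame}
|\dot X|_m\le C_m|X|_1|X|_m,\qquad m\ge1 .
\end{equation}
Finally, apply $e^{sL}$ to \eqref{Z} and average in $s$. The left side becomes $\pa_s(e^{sL}Z)$, whose average is zero, and we obtain \eqref{limit}.
\end{proof}

\section{Finite time breakdown and the loss of uniform bounds}\label{sec:4}

\subsection{The lattice}

The system \eqref{toda} describes a row of particles with masses $\theta^{-2j}$ and momenta $\theta^{-j}a_j$. Neighbors repel each other through exponential forces, as in the Toda lattice \cite{To67}. We shall set the first particle in motion. Conservation of energy confines the particles so tightly that the center of mass can move only a finite distance, while conservation of momentum forces it to move at a constant speed.

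In this subsection we rescale time so that $\gamma=1$. The data are
\begin{equation}\label{data}
a_0=1,\qquad a_j=0\ \ (j\ge1),\qquad y_j=\delta_j:=\delta e^{-j^2}\ \ (j\ge0).
\end{equation}
For every $m\ge1$, the right side of \eqref{toda} is a bounded quadratic map in the norm $|\cdot|_m$. By \eqref{tame}, there is a unique maximal solution on an interval $[0,T_*)$, continuous in all these norms. If $T_*<\infty$, then $|X|_1$ is unbounded.

\begin{theorem}\label{thm:lattice}
Let $R\ge6$ and $\frac13<\theta<1$. For sufficiently small $\delta>0$,
\[
\tfrac14\ln(\delta^{-1})<T_*\le C\ln(\delta^{-1}).
\]
There are times $t_0<t_1<\dots<T_*$ such that, with constants independent of $j$,
\begin{align}
|X(t)|_m&\le C_mR^{mj}&&\text{for }0\le t\le t_j,\ m\ge1,\label{upper}\\
\sum_{i>j}\theta^{-i}a_i(t)&\ge4^{-j-1}&&\text{for }t_j\le t<T_* .\label{lower}
\end{align}
\end{theorem}

\begin{proof}
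Put $\Lambda:=\theta R>2$ and $\lambda_j:=\ln(\delta_j^{-1})=\ln(\delta^{-1})+j^2$. For $j\ge-1$ define
\[
I_j:=\sum_{i>j}\theta^{-i}a_i,\qquad D_j(t):=\int_0^tI_j .
\]
On compact subintervals of $[0,T_*)$, these decay faster than any power of $R^{-j}$. The equations telescope to give
\begin{equation}\label{I}
I_{-1}\equiv1,\qquad \dot I_j=(R/\theta)^jy_j^2,\quad I_j(0)=0\quad(j\ge0).
\end{equation}
Thus all $I_j$ and $D_j$ are nonnegative and nondecreasing, and $D_{-1}(t)=t$. Since $a_j=\theta^j(I_{j-1}-I_j)$, the equation for $y_j$ integrates to
\begin{equation}\label{y}
y_j=\delta_j\exp\big(\Lambda^jB_j\big),\qquad B_j:=(D_{j-1}-D_j)-\theta^2(D_j-D_{j+1}).
\end{equation}
The energy $\sum(a_j^2+y_j^2)$ is conserved, and it is at most $2$ for small $\delta$.

\smallskip
Step 1. \emph{The life span is finite.} The energy bound and \eqref{y} give $B_j\le\Lambda^{-j}(\lambda_j+1)$. Let $w_j=1+\theta^2+\dots+\theta^{2j}$ and $w_{-1}=0$, so that $w_j-\theta^2w_{j-1}=1$. For $t<T_*$,
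\[
t=\sum_{j\ge0}(D_{j-1}-D_j)=\sum_{j\ge0}w_jB_j\le\sum_{j\ge0}(j+1)\Lambda^{-j}(\lambda_j+1)\le C\ln(\delta^{-1}).
\]
This is the upper bound on $T_*$. It allows us to take $\delta$ so small that
\begin{equation}\label{small}
\lambda_0\ge4\Lambda,\qquad 2T_*^2(R/\theta)^i\delta_i\le\Lambda^{-i-1}\quad\text{for all }i\ge0 .
\end{equation}

\smallskip
Step 2. \emph{The lattice is quiet ahead of the front.} Put $d_j:=\frac14\Lambda^{-j-1}\lambda_{j+1}$. Suppose that $D_j(T)\le d_j$ for some $j\ge-1$ and $T<T_*$. We claim that on $[0,T]$, for all $i>j$,
\begin{equation}\label{quiet}
y_i^2\le\delta_i,\qquad I_i\le T_*(R/\theta)^i\delta_i,\qquad D_i+T_*I_i\le\tfrac12d_i .
\end{equation}
The function $\sup_{i>j}D_i/d_i$ is continuous and vanishes at $t=0$. As long as it is at most $1$, we have for $i>j$
\[
\Lambda^iB_i\le\Lambda^i(d_{i-1}+\theta^2d_{i+1})=\frac{\lambda_i}4+\frac{\lambda_{i+2}}{4R^2}\le\frac{\lambda_i}2 .
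\]
By \eqref{y}, this gives the first bound in \eqref{quiet}. The second follows from \eqref{I}. The third follows from \eqref{small}, since $\Lambda^{-i-1}\le\frac12d_i$. The supremum is then at most $\frac12$, and the claim follows by continuity.

Use \eqref{quiet} and $|a_i|\le I_{i-1}+I_i$ for $i\ge j+2$, and the energy bound for $i\le j+1$. We obtain $|X|_m\le C_mR^{mj}$ on $[0,T]$, with $C_m$ independent of $j$ and $T$.

Since $|X|_1$ is unbounded on $[0,T_*)$, each $D_j$ must reach $d_j$ at a first time $t_j<T_*$. This proves \eqref{upper}. The last bound in \eqref{quiet} shows that $t_{j-1}<t_j$. Also $t_{-1}=\frac14\lambda_0$, which gives the lower bound on $T_*$.

\smallskip
Step 3. \emph{Each stage passes on a fixed share of the momentum.} Let $j\ge0$ and $A:=I_{j-1}(t_{j-1})>0$. We show that $I_j(t_j)\ge A/4$. Suppose not. On $[t_{j-1},t_j]$ we then have
\[
\dot B_j=I_{j-1}-(1+\theta^2)I_j+\theta^2I_{j+1}\ge A/2 .
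\]
By \eqref{I} and \eqref{y}, it follows that $\ddot I_j\ge\Lambda^jA\,\dot I_j$ there. Integrating once gives $\dot I_j\ge\Lambda^jA\,\big(I_j-I_j(t_{j-1})\big)$. Integrating again and using \eqref{quiet} at time $t_{j-1}$, we find
\[
I_j(t_j)\ge\Lambda^jA\big(d_j-D_j(t_{j-1})-T_*I_j(t_{j-1})\big)
\ge\frac{\Lambda^jA\,d_j}2=\frac{\lambda_{j+1}}{8\Lambda}A\ge\frac A2 .
\]
This is a contradiction. By induction $I_j(t_j)\ge4^{-j-1}$, and \eqref{lower} follows because $I_j$ is nondecreasing.
\end{proof}

\subsection{The Euler equations}

We now state the main result. A small viscosity costs nothing in the proof, so we consider
\begin{equation}\label{visc}
\pa_tU+\frac1\ep LU+Q(U,U)=\nu\Delta U,\qquad \ep>0,\quad\nu\ge0 .
\end{equation}

\begin{theorem}\label{thm:euler}
Consider the rotating Euler equations \eqref{euler}, and fix $r\in(0,1]$. There is $h>0$ such that the following holds in every box for which $hL_1/L_3$ is rational. There exist the datum $U^\flat$ of an inertial oscillation and a divergence-free field $V\in C^\infty$ such that, for every sufficiently small $\delta>0$, the datum $U^\flat+\delta V$ has these properties.

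{\rm(i)} The limit system \eqref{limit} has a unique smooth solution $W$ on an interval $[0,T_*)$, and
\[
C^{-1}\ln(\delta^{-1})\le T_*\le C\ln(\delta^{-1}),\qquad\lim_{t\uparrow T_*}\|W(t)\|_r=\infty .
\]

{\rm(ii)} Let $T<T_*$ and let $m\ge3$ be an integer. If $\ep+\nu$ is small enough, the solution $U$ of \eqref{visc} is smooth on $[0,T]$, and
\[
\sup_{t\le T}\|U(t)-e^{-tL/\ep}W(t)\|_m\le C_{T,m}(\ep+\nu).
\]

{\rm(iii)} There are $c,\beta>0$ such that, whenever $\ep+\nu$ is small enough, $U$ is smooth up to some time $t<T_*$ at which
\[
\|U(t)\|_r\ge c\,|\ln(\ep+\nu)|^\beta .
\]
\end{theorem}

\begin{proof}
The argument is valid for every $\kappa\in[0,\frac12)$. Choose $n$ as in Section \ref{sec:3}, and so large that $R^r\ge24$. Then $\theta R^r\ge8$. Let $h$ be given by Lemma \ref{lem:h}.

If $hL_1/L_3$ is rational, there is $\rho>0$ such that $\rho L_3$ and $\rho hL_1$ are both multiples of $2\pi$. The scaling $U\mapsto\rho^{-1}U(t,\rho x)$ preserves \eqref{limit}, and changes only the value of $\nu$ in \eqref{visc}, by a fixed factor. We may therefore assume that $L_1=2\pi/h$ and $L_3=2\pi$.

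\smallskip
(i) Insert the solution of Theorem \ref{thm:lattice} in \eqref{ansatz}, restoring the factor $\gamma$ in the time variable. By \eqref{data}, $W(0)=U^\flat+\delta V$, where $U^\flat$ has velocity $(0,-\cos x_3,0)$ and $V$ is a fixed smooth field. By Theorem \ref{thm:chain}, $W$ is a smooth solution of \eqref{limit} on $[0,T_*)$.

The form $\Qb$ inherits the cancellation $\langle Q(U,Y),Y\rangle=0$. Hence the difference $Y$ between $W$ and any other smooth solution satisfies $\frac d{dt}\|Y\|_0^2\le C\|W\|_3\|Y\|_0^2$, which gives uniqueness.

By \eqref{norms}, $|a_i|\le CR^{-ri}\|W\|_r$. For $t_j\le t<T_*$, the bound \eqref{lower} now gives
\[
4^{-j-1}\le C\|W(t)\|_r\sum_{i>j}(\theta R^r)^{-i}\le C\,8^{-j}\|W(t)\|_r .
\]
In other words,
\begin{equation}\label{growth}
\|W(t)\|_r\ge c\,2^j\qquad\text{for }t_j\le t<T_* .
\end{equation}
This proves (i). It also shows that $t_j\to T_*$.

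\smallskip
(ii) Let $U^a(t):=(U^0+\ep Z)(t,t/\ep)$. By \eqref{Z}, this field solves \eqref{visc} up to the residual
\[
\mathcal R=\ep\,\pa_tZ+\ep\,Q(U^0,Z)+\ep\,Q(Z,U^0)+\ep^2Q(Z,Z)-\nu\Delta U^a .
\]
Let $\ep+\nu\le1$ and $\Theta_j:=R^{4(m+3)j}$. By \eqref{Zbound} and \eqref{upper}, on $[0,t_j]$ we have
\[
\|U^a\|_{m+1}+\|Z\|_m\le C\Theta_j,\qquad\|\mathcal R\|_m\le C(\ep+\nu)\Theta_j .
\]
The error $E:=U-U^a$ starts from $-\ep Z(0,0)$ and satisfies
\[
\pa_tE+\frac1\ep LE+Q(U^a+E,E)+Q(E,U^a)=\nu\Delta E-\mathcal R .
\]
The operator $L$ is skew-adjoint on $H^m$, and the viscous term is dissipative. The usual commutator estimate therefore gives, on $[0,t_j]$,
\[
\frac d{dt}\|E\|_m\le C\|E\|_m^2+C\Theta_j\|E\|_m+C(\ep+\nu)\Theta_j .
\]
We apply Gronwall's inequality as long as $\|E\|_m\le1$, and continue $U$ as long as its $H^m$ norm is bounded. We obtain a constant $K$, independent of $j,\ep,\nu$, such that $U$ is smooth on $[0,t_j]$ and
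\begin{equation}\label{error}
\sup_{t\le t_j}\|U(t)-e^{-tL/\ep}W(t)\|_m\le(\ep+\nu)e^{K\Theta_j},
\end{equation}
provided the right side is at most $1$. Choosing $j$ with $t_j\ge T$ proves (ii).

\smallskip
(iii) Take $m=3$, and let $j$ be the largest integer for which the right side of \eqref{error} is at most $1$. Then $KR^{24(j+1)}>|\ln(\ep+\nu)|$. By \eqref{growth} and \eqref{error}, $\|U(t_j)\|_r\ge c\,2^j-1$. This proves (iii), with $\beta=\ln2/(24\ln R)$.
\end{proof}

\begin{remark}
The lower bound \eqref{growth} uses only the amplitudes $a_i$. It is thus the horizontal average of $W$, which is its pressureless part, that becomes singular.
\end{remark}

\subsection{The Boussinesq equations}\label{sec:strat}

When $N>f$, the role of the inertial oscillations is played by a second family of pressureless flows. In these, vertical columns of fluid move up and down, all with the same period $2\pi\ep/N$.

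\begin{theorem}\label{thm:bouss}
Fix $r\in(0,1]$. Conclusions {\rm(i)--(iii)} of Theorem \ref{thm:euler} hold for \eqref{bouss}, with $U^\flat$ the datum of a time-periodic pressureless flow, in each of the following cases.

{\rm(a)} The frequencies $f,N\ge0$ are given, with $\max(f,N)>2\min(f,N)$, and $L_1/L_3$ belongs to a suitable dense subset of $(0,\infty)$.

{\rm(b)} The box is given, and $N/f$ belongs to a suitable dense subset of $(0,\frac12)\cup(2,\infty)$.
\end{theorem}

\begin{proof}
On fields independent of $x_2$, the exchange
\[
x_1\leftrightarrow x_3,\qquad u_1\leftrightarrow u_3,\qquad u_2\leftrightarrow b,\qquad f\leftrightarrow N
\]
preserves \eqref{bouss}, its viscous version and its limit system. We may thus assume that $f>2N$. Replacing $\ep$ by $\ep/f$, we reduce to $f=1$ and $N=\kappa<\frac12$. Part (a) is then contained in the proof of Theorem \ref{thm:euler}.

For (b), let $\mathcal K\subset(0,\frac12)$ be a compact interval. By Lemmas \ref{lem:h} and \ref{lem:gap}, one value of $n$ serves for all $\kappa\in\mathcal K$. For this $n$, the number $h$ is a continuous, strictly increasing function of $\kappa$. Hence $hL_1/L_3$ is rational for a dense set of $\kappa\in\mathcal K$.
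\end{proof}

\begin{remark}
For $f=0$ our solutions have $u_2\equiv0$. Theorem \ref{thm:bouss} therefore also covers the two-dimensional inviscid Boussinesq equations in the limit of strong stable stratification.
\end{remark}

\section{Appendix. Staying away from other resonances}

We prove Lemma \ref{lem:gap}. Write $\sigma=\sigma_p+\sigma_q$, $n_+=n+1$ and $n_-=n$. By \eqref{asym}, $\eta\to0$ as $n\to\infty$, and we assume that $\eta<\frac16$. Since $p\times q\neq0$, the two modes are not both inertial.

\smallskip
Step 1. \emph{An inertial mode $p$ of level $i$ and a wave $q$ of level $j$.} Replacing both modes by their negatives if necessary, we have $\sigma_q=\omega_\pm$. If $\sigma_p=1$, then $\sigma-\omega(p+q)\ge\omega_-$. If $\sigma_p=-1$, then
\[
\sigma=-\omega_\mp,\qquad \omega(p+q)=\varphi\Big(\frac{|n_\pm+\iota R^{i-j}|}h\Big),\qquad\iota\in\{1,-1\}.
\]
As $i-j$ tends to $-\infty$ or $+\infty$, the last expression tends to $\omega_\pm$ or $1$. Both limits differ from $\omega_\mp$. Hence \eqref{gap} holds with a uniform $g$, unless $\omega(p+q)=\omega_\mp$ exactly.

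Since $\varphi$ is strictly increasing, equality means $|n_\pm+\iota R^{i-j}|=n_\mp$, and so $i=j$ or $i=j+1$. In that case $(-p-q,\omega_\mp)$ is a wave of level $j$, of the other kind than $q$. It completes $p$ and $q$ to a chain triad.

\smallskip
Step 2. \emph{Two waves of different levels.} Here $|\sigma|$ lies within $2\eta$ of $0$ or of $1$. If $j$ is the higher level, then
\[
|(p+q)_1|=hR^j\big(1+O(n^{-1})\big),\qquad|(p+q)_3|=nR^j\big(1+O(n^{-1})\big),
\]
uniformly in both levels. By \eqref{asym}, $\omega(p+q)\to\frac12$ uniformly as $n\to\infty$. Thus \eqref{gap} holds with $g=\frac14$ for large $n$.

\smallskip
Step 3. \emph{Two waves of the same level.} By dilation we may take the level to be $0$. There are then finitely many pairs, and it suffices to show that $|\sigma|\ne\omega(p+q)$ outside the chain triads.

Suppose first that $(p+q)_1=0$, so that $\omega(p+q)=1$. Two waves of the same kind then have $\sigma=0$. Two waves of different kinds belong to a chain triad.

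Otherwise $|(p+q)_1|=2h$. Two waves of the same kind then satisfy
\[
|\sigma|\ge1-2\eta>\omega_+\ge\omega(p+q).
\]
Two waves of different kinds have $|\sigma|=2\eta$, and $|(p+q)_3|$ is $R$ or $1$. In the first case $\omega(p+q)>\omega_->2\eta$. In the second case $\omega(p+q)=\varphi(\frac1{2h})$. If $\kappa>0$, this exceeds $\kappa$, and $\kappa>2\eta$ for large $n$. If $\kappa=0$, then \eqref{asym} gives $2\eta h\to(\frac34)^{3/2}>\frac12$, so that for large $n$
\[
\varphi\Big(\frac1{2h}\Big)<\frac1{2h}<2\eta .
\]

Each condition imposed on $n$ is uniform for $\kappa$ in a compact subset of $(0,\frac12)$. This completes the proof. \qed

\end{document}
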